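# Symplectic balls in toric manifolds and in symmetric convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Gromov width of every symplectic toric manifold up to a factor 2. Suitably normalized, it lies between one half of the lattice width of the momentum polytope and the lattice width itself, and neither constant can be improved uniformly in the dimension. We also prove that the Gromov width of a centrally symmetric convex body in $\mathbb R^{2n}$ is at least one eighth of its cylindrical capacity. Hence all normalized symplectic capacities agree on such bodies up to a factor 8, which settles the asymptotic form of the strong Viterbo conjecture in the symmetric case. We end with remarks on bodies without symmetry.

## 1. The main theorems

Let $\mathbb B_r$ be the closed ball of radius $r$ in $\mathbb C^n=\mathbb R^n\times\mathbb R^n$, with the form $\sigma_0=\sum dx_i\wedge dy_i$. The first thing to ask about the space of symplectic embeddings of $\mathbb B_r$ into a symplectic $2n$-manifold $(M,\sigma)$ is whether it is empty. The answer is recorded by the *Gromov width*
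$$c_G(M)=\sup\{\pi r^2 : \mathbb B_r\text{ embeds symplectically into }M\}.$$
Holomorphic curves bound $c_G$ from above in every dimension [G]. In dimension four they also produce embeddings [MP], [B]. In higher dimensions large balls are much harder to find. For toric manifolds and for convex bodies, the known general lower bounds fall short of the upper bounds by factors that grow with $n$. We remove this dependence on $n$ for all toric manifolds and for all centrally symmetric convex bodies.

A *symplectic toric manifold* is a closed connected symplectic $2n$-manifold with an effective Hamiltonian action of $\mathbb T^n$. It is determined by its momentum polytope $\Delta\subset\mathbb R^n$ [De]. We use the normalization of [P], in which $\mathbb T^n=\mathbb R^n/\pi\mathbb Z^n$ and the momentum map of $\mathbb C^n$ is $(|z_1|^2,\dots,|z_n|^2)$.

Pelayo [P] computed the homotopy type of the space of *equivariant* embeddings $\mathbb B_r\to M$. That space is nonempty exactly when, at some vertex of $\Delta$, all edges have lattice length greater than $r^2$. Small blow-ups at the vertices make this threshold as small as one likes, while barely changing $\Delta$. Without equivariance, the threshold is governed by the following two numbers.

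**Definition 1.1.** The *lattice width* of a convex body $\Delta\subset\mathbb R^n$ is
$$\operatorname{lw}(\Delta)=\min_{u\in\mathbb Z^n\setminus\{0\}}\ \max_{a,a'\in\Delta}\langle a-a',u\rangle .$$
Its *asymmetry* $s(\Delta)$ is the least $s$ such that $-K\subset sK$ for some translate $K$ of $\Delta$.

It is classical that $1\le s(\Delta)\le n$, and $s(\Delta)=1$ means that $\Delta$ has a center of symmetry.

**Theorem 1.2.** *Every symplectic toric $2n$-manifold $M$ with momentum polytope $\Delta$ satisfies*
$$\frac12\Big(1+\frac1{s(\Delta)}\Big)\operatorname{lw}(\Delta)\ \le\ \frac{c_G(M)}{\pi}\ \le\ \operatorname{lw}(\Delta).$$
*In particular, the space of symplectic embeddings $\mathbb B_r\to M$ is nonempty if $r^2<\frac{n+1}{2n}\operatorname{lw}(\Delta)$, and empty if $r^2>\operatorname{lw}(\Delta)$.*

The new part is the lower bound. The upper bound was conjectured by Averkov, Hofscheier and Nill [AHN], after work of Lu [L]. It follows from the theory of minimal rational curves, see [BC].

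Lower bounds of the form $\epsilon_n\operatorname{lw}(\Delta)$, with $\epsilon_n\to0$, follow from [AHN] and from the estimates of Ambro and Ito for Seshadri constants [AI]. The usual constructions of balls [T], [L], [LMS] inscribe in $\Delta$ a simplex or a cross-polytope spanned by segments of lattice length $r^2$. They must in general lose a factor of order $n$. Indeed, there are self-dual lattices whose nonzero vectors have length at least $c\sqrt n$ [MH, Ch. II, §9]. For such a lattice, every rational segment in a Euclidean ball has lattice length $O(\operatorname{lw}/n)$.

**Example 1.3.** The upper bound is attained by $\mathbb{CP}^n$. To test the lower bound, let $P$ be the simplex with vertices $e_1,\dots,e_n,-\sum e_i$. Then $n!\operatorname{vol}(P)=n+1$. Also $\operatorname{lw}(P)=2$, because a nonzero integral functional takes on the vertices integer values that sum to zero.

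Let $Q$ be a Delzant polytope whose normal fan refines that of $P$. Then $P+\epsilon Q$ is the polytope of a toric manifold $M_\epsilon$, and comparing volumes gives
$$\limsup_{\epsilon\to0}\ \frac{c_G(M_\epsilon)}{\pi\operatorname{lw}(P+\epsilon Q)}\le\frac{(n+1)^{1/n}}2 .$$
So $1/2$ is the best constant valid in all dimensions. ⊘

We turn to convex bodies $K\subset\mathbb R^{2n}$, and write $c_G(K)$ for the Gromov width of the interior. The *cylindrical capacity* $c_Z(K)$ is the infimum of the numbers $\pi r^2$ such that $K$ embeds symplectically into $\{|z_1|<r\}$. Every normalized symplectic capacity lies between $c_G$ and $c_Z$.

The strong Viterbo conjecture asserted that $c_G=c_Z$ on convex bodies. It was disproved by Haim-Kislev and Ostrover [HO]. Its asymptotic form [Os], [GO] asks whether $c_Z/c_G$ is bounded by an absolute constant. For $K=-K$, John's ellipsoid gives the bound $2n$, cf. [V].

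For $K=-K$ put
$$K^\sigma=\{u:|\sigma_0(u,z)|\le1\text{ for all }z\in K\},\qquad \ell(K)=\Big(\max_{u,v\in K^\sigma}\sigma_0(u,v)\Big)^{-1}.$$
Gluskin and Ostrover [GO] proved that the Ekeland–Hofer–Zehnder capacity, the displacement energy and $c_Z$ are all comparable to $\ell(K)$ with absolute constants. This left the Gromov width, which is the smallest capacity.

**Theorem 1.4.** *Every centrally symmetric convex body $K\subset\mathbb R^{2n}$ satisfies*
$$\tfrac12\,\ell(K)\le c_G(K)\le c_Z(K)\le4\,\ell(K).$$
*Hence any two normalized symplectic capacities of $K$ differ by a factor of at most $8$.*

**Example 1.5.** Suppose that $2n-1$ is a prime congruent to $3$ modulo $4$. Paley's conference matrix $C$ of order $2n$ is skew-symmetric, has entries $\pm1$ off the diagonal, and satisfies $CC^{\rm t}=(2n-1)I$. So $\sigma_0$ has matrix $C/\sqrt{2n-1}$ in some orthonormal basis. The cube $K=[-1,1]^{2n}$ in that basis has $\ell(K)=\sqrt{2n-1}$. It therefore contains a symplectic ball whose radius is of order $n^{1/4}$. A *linear* symplectic ball in $K$ has radius at most $1$, since the unit ball is the ellipsoid of largest volume in $K$. ⊘

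Both theorems rest on the following embedding result. For a convex body $K\subset\mathbb R^n$ let
$$T_K=\{y\in\mathbb R^n:|\langle a,y\rangle|\le1\text{ for all }a\in K\}.$$

**Proposition 1.6.** *Let $K\subset\mathbb R^n$ be a convex body with $0\in\operatorname{int}K$ and $-K\subset sK$, where $s\geq 1$. Then $c_G(K\times T_K)\ge2(1+1/s)$.*

When $s=1$, the body $T_K$ is the polar of $K$, and the proposition is the lower bound in the main theorem of the recent preprint [OAI]. The case $s(\Delta)=1$ of Theorem 1.2 already follows from that work. To our knowledge the scheme of Section 2 is also due to [OAI], and we claim no novelty for it. It consists of a lens-shaped plane domain, high powers of its Riemann map, and integration along horizontal lines.

We add two ingredients. The first is an asymmetric lens (Lemma 2.1), which handles arbitrary polytopes; applying the symmetric result to $K\cap(-K)$ can lose a factor of order $n$. The second is a nonlinear Lagrangian section (Lemma 3.1), which places a large Lagrangian product inside an arbitrary symmetric body. The proofs below do not depend on [OAI].

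## 2. Proof of Theorem 1.2

The proof has three steps. Step 1 constructs a plane domain. Step 2 finds a ball in a Kähler domain built from it. Step 3 embeds that domain into a product, which proves Proposition 1.6 and then the theorem. We use the following conventions.

i) $\mathbb D$ is the open unit disc, and $dd^c=\frac i2\partial\bar\partial$, so that $dd^c|z|^2=\sigma_0$.

ii) For $A,B\subset\mathbb R^n$ and $a,b>0$ we have $c_G(aA\times bB)=ab\,c_G(A\times B)$.

iii) We fix $s\ge1$ and put
$$\alpha=\frac{\pi}{1+s},\qquad \beta=s\alpha=\pi-\alpha .$$

*Step 1: An asymmetric lens.*

We want a domain whose harmonic measure is uniformly distributed with respect to height, with different densities on its right and left sides.

**Lemma 2.1.** *There is a bounded convex domain $G\subset\{\zeta=\xi+i\eta:|\eta|<\alpha\beta\}$ containing $0$, and a biholomorphism $g:G\to\mathbb D$ with $g(0)=0$, with the following property. Put $\rho_k=k|g|^{2k-2}|g'|^2$ for integers $k\ge1$. There are smooth functions $m_k:G\to\mathbb R$ with $\partial_\xi m_k=\rho_k$ such that, for each $\epsilon\in(0,1)$,*
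$$-\frac{|g|^{2k}}{2(1-\epsilon)\beta}-e_k\ \le\ m_k\ \le\ \frac{|g|^{2k}}{2(1-\epsilon)\alpha}+e_k\quad\text{on }G,\tag{2.1}$$
*where the constants $e_k=e_k(\epsilon)\ge 0$ tend to $0$ as $k\to\infty$.*

*Proof.* For $w\in\mathbb D$ define, using principal logarithms,
$$S(w)=i\log(1-e^{i\beta}w)-i\log(1-e^{-i\beta}w),\qquad F(w)=2\sum_{j\ge1}\frac{\sin j\beta}{j^2}\,w^j .$$
Then $wF'(w)=S(w)$, and $F$ is continuous on $\overline{\mathbb D}$.

The Möbius map $(1-e^{-i\beta}w)/(1-e^{i\beta}w)$ takes $\mathbb D$ onto the half-plane $\{-\beta<\arg<\alpha\}$. Hence $S$ maps $\mathbb D$ conformally onto the strip $\{-\beta<\operatorname{Re}<\alpha\}$, with $S(0)=0$. The strip is star-shaped about $0$, so
$$\operatorname{Re}\big(wS'/S\big)>0\quad\text{on }\mathbb D .\tag{2.2}$$
Since $wS'/S=1+wF''/F'$, the map $F$ is univalent with convex image. For both facts see [Du, §2.5]. Set $G=F(\mathbb D)$ and $g=F^{-1}$.

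The function $\operatorname{Im}F$ vanishes on the real axis, and
$$\partial_\theta\operatorname{Im}F(re^{i\theta})=\operatorname{Re}S(re^{i\theta})\in(-\beta,\alpha).$$
Integrating from $0$ and from $\pi$ gives, for $0<\theta<\pi$,
$$-\min\{\beta\theta,\alpha(\pi-\theta)\}<\operatorname{Im}F(re^{i\theta})<\min\{\alpha\theta,\beta(\pi-\theta)\}.$$
Both minima are at most $\alpha\beta$. By conjugation symmetry, $|\eta|<\alpha\beta$ on $G$.

Let $h=\operatorname{Re}(S\circ g)$. With $w=g(\zeta)$ we have $g'=w/S$, and therefore
$$\partial_\xi h=\operatorname{Re}\big(wS'/S\big)>0,\qquad \rho_k=\frac{k|w|^{2k}}{|S|^2},\qquad \partial_\xi|g|^{2k}=2h\rho_k .\tag{2.3}$$
The set $\{\operatorname{Re}S=0\}$ is an arc joining $e^{-i\beta}$ to $e^{i\beta}$, and
$$\operatorname{Im}F(e^{\pm i\beta})=\pm2\sum_{j\ge1}\frac{\sin^2j\beta}{j^2}=\pm\alpha\beta .$$
So $h$ vanishes somewhere on each horizontal slice of $G$. By (2.3) the zero $\xi_0(\eta)$ is unique and depends smoothly on $\eta$. Define
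$$m_k(\xi+i\eta)=\int_{\xi_0(\eta)}^{\xi}\rho_k(t+i\eta)\,dt .$$

We first estimate the integrand over the set
$$\Lambda=\{w\in\mathbb D:-(1-\epsilon)\beta\le\operatorname{Re}S(w)\le(1-\epsilon)\alpha\},$$
whose closure meets the unit circle only at $e^{\pm i\beta}$. Let
$$W(w)=|S/w|^2\operatorname{Re}(wS'/S)=|w|^{-2}\operatorname{Re}\big(wS'\,\overline S\big).$$
By (2.2), $W$ is continuous and positive on $\mathbb D$. By (2.3), $\rho_k/\partial_\xi h=k|w|^{2k-2}/W$. We claim that
$$(1-|w|^2)\,W(w)\to\infty\quad\text{as }|w|\to1\text{ in }\Lambda .\tag{2.4}$$

By symmetry we may let $w\to e^{i\beta}$. Put $v=1-e^{-i\beta}w$. Then
$$\operatorname{Re}S=\arg v+\frac\pi2-\beta+o(1).$$
So on $\Lambda$, for small $v$, we have $\operatorname{Re}v\ge c|v|$ with $c=c(\epsilon)>0$. It follows that $1-|w|^2=2\operatorname{Re}v-|v|^2\ge c|v|$ for small $v$. Moreover $S=i\log(1/|v|)+O(1)$ and $wS'=i/v+O(1)$. Thus
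$$\operatorname{Re}\big(wS'\,\overline S\big)=\log(1/|v|)\operatorname{Re}(1/v)+O(1/|v|)\ \ge\ \frac{c\log(1/|v|)-O(1)}{|v|},$$
which proves (2.4).

Now $k|w|^{2k-2}(1-|w|^2)\le1$, and $k|w|^{2k-2}\to0$ uniformly on compact subsets of $\mathbb D$. Together with (2.4), this shows that
$$e_k:=\pi\sup_{\Lambda}\frac{k|w|^{2k-2}}{W}\longrightarrow0 .$$

Suppose that $\xi\ge\xi_0(\eta)$, so that $m_k\ge0$. Split the interval of integration according to the value of the increasing function $h$. Where $h\le(1-\epsilon)\alpha$, we have $\rho_k\le(e_k/\pi)\,\partial_\xi h$, so this part contributes at most $e_k$. On the remaining part, (2.3) gives
$$\rho_k\le\frac{\partial_\xi|g|^{2k}}{2(1-\epsilon)\alpha},$$
so it contributes at most $|g(\zeta)|^{2k}/(2(1-\epsilon)\alpha)$.

If $\xi\le\xi_0(\eta)$, then $m_k\le0$. Where $h\ge-(1-\epsilon)\beta$, the contribution to $|m_k|$ is again at most $e_k$. Elsewhere $\rho_k\le-\partial_\xi|g|^{2k}/(2(1-\epsilon)\beta)$. This proves (2.1). ∎

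*Step 2: A ball in a Kähler domain.*

Let $a_1,\dots,a_N$ span $\mathbb R^n$. For $z=x+iy\in\mathbb C^n$ write
$$\zeta_j=\xi_j+i\eta_j=\langle a_j,x\rangle+i\langle a_j,y\rangle .$$
The set $D_0=\{z:\zeta_j\in G\text{ for all }j\}$ is open, bounded and convex. For $k\ge1$ and $\delta>0$ put
$$\tau=\sum_{j=1}^N|g(\zeta_j)|^{2k},\qquad D=\{z\in D_0:\tau<1\},\qquad \Phi=\frac\tau k+\delta|z|^2 .$$

The next lemma converts a logarithmic pole into a ball. This device is familiar from the relation between Seshadri constants and symplectic embeddings [MP].

**Lemma 2.2.** *For all $k$ and $\delta$, we have $c_G(D,dd^c\Phi)\ge\pi$.*

*Proof.* The function $\tau$ vanishes only at $0$, satisfies $\tau=O(|z|^{2k})$, and has plurisubharmonic logarithm. For $t<1$, the set $\{\tau\le t\}$ is compact in $D$.

Fix $0<\lambda<\lambda'<t<1$. Choose a smooth convex increasing function $\chi:\mathbb R\to\mathbb R$ with $\chi(u)=e^u$ for $u\ge\log t$, and $\chi'(u)=\lambda'$ for $u$ sufficiently negative. Then
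$$\Phi_1=\frac1k\,\chi(\log\tau)+\delta|z|^2$$
is smooth and strictly plurisubharmonic on $D\setminus\{0\}$. It equals $\Phi$ where $\tau\ge t$, and $\Phi_1\le\lambda'\log|z|^2+O(1)$ near $0$.

Choose a ball $\mathbb B_{r_1}\subset\{\tau<t\}$. For $0<\nu\le1$ let
$$\psi_\nu=\lambda\log(\nu+|z|^2)-C,$$
where $C$ is so large that $\psi_\nu<\Phi_1-1$ on $\partial\mathbb B_{r_1}$ for all such $\nu$. Since $\psi_\nu\ge\lambda\log|z|^2-C$ and $\lambda<\lambda'$, there is $r_0\in(0,r_1)$, independent of $\nu$, with $\psi_\nu>\Phi_1+1$ on $\mathbb B_{r_0}\setminus\{0\}$.

On $\mathbb B_{r_1}$, replace $\Phi_1$ by a regularized maximum of $\Phi_1$ and $\psi_\nu$ that equals the ordinary maximum where the two differ by at least $1$ [Dem, Lemma I.5.18]. This gives a smooth strictly plurisubharmonic function $\Phi_2$ on $D$. It equals $\psi_\nu$ on $\mathbb B_{r_0}$, and equals $\Phi$ outside a compact set.

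The forms $dd^c((1-u)\Phi+u\Phi_2)$, $0\le u\le1$, are Kähler, and their derivative in $u$ has a compactly supported primitive. By Moser's argument, $(D,dd^c\Phi)$ and $(D,dd^c\Phi_2)$ are symplectomorphic.

Finally, the map $z\mapsto\sqrt{\lambda/(\nu+|z|^2)}\;z$ identifies $(\mathbb B_{r_0},dd^c\psi_\nu)$ with a standard ball of squared radius $\lambda r_0^2/(\nu+r_0^2)$. Let $\nu\to0$, and then $\lambda\to1$. ∎

*Step 3: The embedding into a product, and conclusion.*

*Proof of Proposition 1.6.* Suppose first that $K$ is a polytope, and let $a_1,\dots,a_N$ be its vertices. Define $\Psi:D_0\to\mathbb R^n\times\mathbb R^n$ by
$$\Psi(x+iy)=(p,y),\qquad p=\delta x+\sum_{j=1}^Nm_k(\zeta_j)\,a_j .$$
Then
$$\Psi^*\sigma_0=\delta\sigma_0+\sum_jd\big(m_k(\zeta_j)\big)\wedge d\eta_j=\delta\sigma_0+\sum_j\rho_k(\zeta_j)\,d\xi_j\wedge d\eta_j=dd^c\Phi .$$
For fixed $y$, the variable $x$ ranges over a convex set. On this set the matrix
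$$\frac{\partial p}{\partial x}=\delta I+\sum_j\rho_k(\zeta_j)\,a_ja_j^{\rm t}$$
is positive definite. So $\Psi$ is injective, and it is a symplectic embedding.

We now locate $\Psi(D)$. Since $|\eta_j|<\alpha\beta$ for all $j$, we have $y\in\alpha\beta\,T_K$. For a real number $m$, the vector $ma_j$ lies in $mK$ if $m\ge0$, and in $s|m|K$ if $m\le0$. Fix $\epsilon\in(0,1/2)$. Because $s/\beta=1/\alpha$, the estimate (2.1) gives
$$\sum_jm_k(\zeta_j)\,a_j\in\Big(\frac{\tau}{2(1-\epsilon)\alpha}+Nse_k\Big)K .$$
On $D$ we have $\tau<1$, and $x$ is bounded independently of $k$ and $\delta$. Hence, for $k$ large and $\delta$ small,
$$\Psi(D)\subset\frac1{2(1-2\epsilon)\alpha}K\times\alpha\beta\,T_K .$$
Lemma 2.2 now gives $c_G(K\times T_K)\ge2\pi(1-2\epsilon)/\beta$. Let $\epsilon\to0$, and note that $2\pi/\beta=2(1+1/s)$.

For a general $K$, choose a polytope $K'$ with $K'\subset K\subset(1+\epsilon)K'$. Then $-K'\subset s(1+\epsilon)K'$ and $T_{K'}\subset(1+\epsilon)T_K$. Apply the result to $K'$ and let $\epsilon\to0$. ∎

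*The lower bound in Theorem 1.2.* Let $s=s(\Delta)$, and translate $\Delta$ so that $-\Delta\subset s\Delta$. This forces $0\in\operatorname{int}\Delta$. In action-angle coordinates, the part of $M$ over $\operatorname{int}\Delta$ is
$$\Big(\operatorname{int}\Delta\times\mathbb R^n/\pi\mathbb Z^n,\ \sum dx_i\wedge dy_i\Big).$$

Put $b=\pi\operatorname{lw}(\Delta)/4$. Suppose that two points of $b\operatorname{int}T_\Delta$ differ by $\pi u$, with $u\in\mathbb Z^n$. Then $|\langle a,u\rangle|<\operatorname{lw}(\Delta)/2$ for all $a\in\Delta$, so $u=0$ by Definition 1.1. Thus $\operatorname{int}\Delta\times b\operatorname{int}T_\Delta$ embeds symplectically into $M$. Proposition 1.6 gives
$$c_G(M)\ge2b\Big(1+\frac1s\Big)=\frac\pi2\Big(1+\frac1s\Big)\operatorname{lw}(\Delta).$$

*The upper bound in Theorem 1.2.* We recall the argument, which is due to Kollár [K] and Ruan [R]; compare [BC]. The manifold $M$ is a smooth projective toric variety, and $\sigma$ is a Kähler form. Fix a point $q$ in the open complex orbit.

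Let $u$ realize the lattice width. The orbit of $q$ under the corresponding subgroup $\mathbb C^*$ runs from the minimum to the maximum of the $u$-component of the momentum map. Its closure is therefore a rational curve of area $\pi\operatorname{lw}(\Delta)$. Let $A$ be the class of a rational curve of least area through $q$. Then $\sigma(A)\le\pi\operatorname{lw}(\Delta)$.

By minimality, every genus zero stable map in the class $A$ through $q$ is irreducible and simple. It is also regular, because holomorphic vector fields span $T_qM$. These curves thus form a nonempty smooth projective family of the expected complex dimension $d$. Requiring them to meet $d$ general linear sections of codimension two yields a positive Gromov–Witten invariant with a point constraint. Gromov's monotonicity argument [G] then gives $c_G(M)\le\sigma(A)$. This completes the proof of Theorem 1.2. ∎

## 3. Proof of Theorem 1.4

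The upper bound is elementary and appears in [GO]. Write $\ell=\ell(K)$, and choose $u,v\in K^\sigma$ with $\sigma_0(u,v)=1/\ell$. For a suitable sign, the functions $x_1=\sigma_0(u,\cdot)$ and $y_1=\pm\ell\,\sigma_0(v,\cdot)$ extend to linear Darboux coordinates. On $K$ we have $|x_1|\le1$ and $|y_1|\le\ell$. Hence $c_Z(K)\le4\ell$. The inequality $c_G\le c_Z$ is the non-squeezing theorem [G].

It remains to prove the lower bound. Both $\ell$ and $c_G$ are monotone under inclusion and homogeneous of degree two. By approximation and scaling, we may assume that $\partial K$ is smooth and that $\ell(K)=1$.

Let $\|\cdot\|$ be the norm with unit ball $K$, and put $L=K^\sigma$. By the bipolar theorem $L^\sigma=K$, so the condition $\ell(K)=1$ gives
$$L\subset K .\tag{3.1}$$
Let $U\subset\mathbb R^n$ be the image of $L$ under the projection $(x,y)\mapsto x$. It is a symmetric convex body. If $y\in T_U$ and $(x_0,y_0)\in L$, then
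$$\big|\sigma_0\big((x_0,y_0),(0,y)\big)\big|=|\langle x_0,y\rangle|\le1 .$$
Therefore
$$\{0\}\times T_U\subset K .\tag{3.2}$$

The set $U\times\{0\}$ need not lie in any fixed multiple of $K$. We replace it by a curved Lagrangian submanifold.

**Lemma 3.1.** *For every $\epsilon\in(0,1)$ there is a smooth function $f_\epsilon:\mathbb R^n\to\mathbb R$ such that $(x,\nabla f_\epsilon(x))\in2K$ for all $x\in(1-\epsilon)U$.*

*Proof.* Define
$$E(x,y)=\tfrac12\langle x,y\rangle+\tfrac14\|(x,y)\|^2,\qquad f(x)=\min_{y\in\mathbb R^n}E(x,y).$$
The function $E$ is $C^1$. It tends to $+\infty$ as $|y|\to\infty$, locally uniformly in $x$. So the minimum exists and $f$ is locally Lipschitz. In particular, $f$ is differentiable almost everywhere.

Let $x\in U$ be a point of differentiability, and let $z=(x,y)$ realize the minimum. Then $\partial_yE(z)=0$. Also $\nabla f(x)=\partial_xE(z)$, since $E(\cdot,y)-f$ has a minimum at $x$.

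Define $z'=(x',y')$ by
$$d\big(\tfrac12\|\cdot\|^2\big)_z(v)=\sigma_0(v,z')\quad\text{for all }v\in\mathbb R^{2n}.$$
This differential is bounded in absolute value by $\|z\|$ on $K$, and it takes the value $\|z\|^2$ at $v=z$. Thus $z'\in\|z\|L$. By (3.1),
$$\|z'\|\le\|z\|,\qquad \sigma_0(z,z')=\|z\|^2 .\tag{3.3}$$
The partial gradients of $\frac12\|\cdot\|^2$ at $z$ with respect to $x$ and $y$ are $y'$ and $-x'$. Hence $\partial_yE(z)=\frac12(x-x')$ and $\partial_xE(z)=\frac12(y+y')$. It follows that
$$x'=x,\qquad (x,\nabla f(x))=\tfrac12(z+z').\tag{3.4}$$

Since $x\in U$, there is a point $z_0\in L$ with first component $x$. The vectors $z-z_0$ and $z'-z_0$ lie in the Lagrangian subspace $\{0\}\times\mathbb R^n$, so $\sigma_0(z-z_0,z'-z_0)=0$. Expanding this identity and using (3.3), we obtain
$$\|z\|^2=\sigma_0(z,z_0)+\sigma_0(z_0,z')\le\|z\|+\|z'\|\le2\|z\| .$$
So $\|z'\|\le\|z\|\le2$. By (3.4), $(x,\nabla f(x))\in2K$ for almost every $x\in U$.

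Let $f_\epsilon$ be the convolution of $f$ with a smooth even probability density supported in $\epsilon U$. For $x\in(1-\epsilon)U$, the point $(x,\nabla f_\epsilon(x))$ is an average of points $(\tilde x,\nabla f(\tilde x))$ with $\tilde x\in U$. It lies in $2K$ by convexity. ∎

The shear $(x,y)\mapsto(x,y+\nabla f_\epsilon(x))$ is a symplectomorphism of $\mathbb R^{2n}$. By Lemma 3.1 and (3.2), it maps $(1-\epsilon)U\times2T_U$ into $2K+2K=4K$. Proposition 1.6 with $s=1$ gives
$$16\,c_G(K)=c_G(4K)\ge2(1-\epsilon)\,c_G(U\times T_U)\ge8(1-\epsilon).$$
Letting $\epsilon\to0$ gives $c_G(K)\ge1/2$. This completes the proof of Theorem 1.4. ∎

## 4. Remarks on the non-symmetric case of Theorem 1.4

Theorem 1.2 needs no symmetry, but Theorem 1.4 does. The following part of the asymptotic conjecture is not settled here.

**Question 4.1.** Is $c_Z(K)/c_G(K)$ bounded by an absolute constant over all convex bodies $K$ in all dimensions? ⊘

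If $-K\subset sK$, then $K\cap(-K)\subset K\subset s\,(K\cap(-K))$. Theorem 1.4 therefore gives
$$c_Z(K)\le8\,s(K)^2\,c_G(K).$$
So the answer is positive for bodies of bounded asymmetry. It is also positive for the following class, in which the asymmetry is unbounded.

**Proposition 4.2.** *Let $A\subset\mathbb R^n$ be any convex body, and let $B\subset\mathbb R^n$ be a convex body with $B=-B$. Put*
$$d=\min_{y\in\partial B}\ \max_{a,a'\in A}\langle a-a',y\rangle .$$
*Then*
$$\Big(1+\frac1{s(A)}\Big)d\le c_G(A\times B)\le c_Z(A\times B)\le2d .$$

*Proof.* Translate $A$ so that $-A\subset s(A)A$. If $y\in T_A$, then $\max_{a,a'\in A}\langle a-a',y\rangle\le2$, and so $y\in(2/d)B$. Thus $A\times\frac d2T_A\subset A\times B$, and Proposition 1.6 gives the first inequality.

For the last inequality, let $y_0\in\partial B$ realize $d$. Choose $x_0$ with $\langle x_0,y_0\rangle=1$ and $|\langle x_0,\cdot\rangle|\le1$ on $B$. The functions $\langle x,y_0\rangle$ and $\langle x_0,y\rangle$ are conjugate linear Darboux coordinates. On $A\times B$ they range over intervals of lengths $d$ and $2$. ∎

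The obstacle in Question 4.1 is that Proposition 1.6 allows only one factor of the product to be asymmetric. The lens treats the two signs of each $\xi_j$ differently, but it confines $\eta_j$ to a symmetric interval. A first case to decide is the Lagrangian product of two arbitrary simplices.
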